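\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bL}{\overline L}
\newcommand{\p}[1]{\medskip\noindent\emph{#1}.}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Finite generation of Torelli homology]{The homology of the Torelli group is finitely generated up to degree $(3g-9)/2$}
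\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Torelli group}

\begin{abstract}
We prove that the $k$th integral homology group of the Torelli group of a surface of genus $g$ is finitely generated whenever $2k\le 3g-9$. This extends Gaifullin's range $k\le g-2$. Finite generation is known to fail in degree $2g-3$.
\end{abstract}

\maketitle

\section{Introduction}

Write $S_g$ for the closed oriented surface of genus $g$, and set $H=H_1(S_g;\Z)$. The \emph{Torelli group} $\cI_g$ consists of the mapping classes that act trivially on $H$. The exact sequence
\[
1\to\cI_g\to\Mod(S_g)\to\Sp(2g,\Z)\to1
\]
makes its homology a module over $\Sp(2g,\Z)$. The same applies to the Torelli group $\cI_g^1$ of the surface $S_g^1$ with one boundary component. We study the following question of Bestvina (see \cite{Min}).

\begin{question}\label{question}
In which degrees is the homology of $\cI_g$ finitely generated?
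\end{question}

\noindent Our main result is the following.

\begin{theorem}\label{mainthm}
If $2k\le 3g-9$, then $H_k(\cI_g;\Z)$ and $H_k(\cI_g^1;\Z)$ are finitely generated.
\end{theorem}

\p{Earlier work on Question~\ref{question}} Johnson showed that $\cI_g$ is finitely generated for $g\ge3$ \cite{Joh}, and Mess showed that $\cI_2$ is free of infinite rank \cite{Mess}. Minahan proved that $H_2(\cI_g;\Q)$ is finite dimensional for $g\ge51$ \cite{Min}, and Minahan--Putman lowered this to $g\ge5$ \cite{MP}. Gaifullin then proved that $H_k(\cI_g;\Z)$ is finitely generated for $k\le g-2$ \cite{Gai2} and for $(k,g)=(2,3)$ \cite{Gai3}. In the other direction, $\cI_g$ has cohomological dimension $3g-5$, and $H_k(\cI_g;\Z)$ is infinitely generated for $2g-3\le k\le3g-5$, by Bestvina--Bux--Margalit \cite{BBM} and Gaifullin \cite{Gai1}.

Theorem~\ref{mainthm} therefore settles about half of the remaining degrees. The best possible range would be $k\le2g-4$, and we do not reach it.

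\subsection{The outline of the proof of Theorem~\ref{mainthm}}
Let $t_a(z)=z+\langle a,z\rangle a$ be the transvection along $a\in H$. Nearly all of the paper goes into the next result.

\begin{theorem}\label{torsionthm}
Let $2k\le3g-9$ and let $a\in H$ be primitive. Each class in $H_k(\cI_g;\Z)$ or $H_k(\cI_g^1;\Z)$ is killed by a product of operators $1-t_a^j$ with $j\ge1$.
\end{theorem}

Theorem~\ref{mainthm} follows from this and the bounded generation of $\Sp(2g,\Z)$. This last step is Gaifullin's idea \cite{Gai2,Gai3}.

\subsection{The proof of Theorem~\ref{torsionthm}}
The papers \cite{Min,Gai2} use the complex of homologous curves. It has dimension $g-2$, which accounts for the range in \cite{Gai2}. We use a contractible complex of curves orthogonal to $a$, and filter it by the complementary piece $X_0$ containing a fixed boundary component.

Suppose that $X_0$ has genus $g-s$. The curves outside $X_0$ produce a shift in degree. Pushing the boundary components of $X_0$ produces a further shift, as long as these pushes act on homology with nontrivial eigenvalues. The two shifts add up to at least $3s/2$, so we can induct on the genus. Nontrivial eigenvalues come from the commutation relations in unipotent subgroups of $\Sp(2g,\Z)$. The induction misses modules that resemble a permutation module on isotropic subspaces. We exclude those using the positivity of multitwists.

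\subsection{The outline of the paper}
Section~\ref{algsection} contains the algebra and Section~\ref{complexsection} the connectivity results. Section~\ref{capsection} studies pushes of boundary components, and Section~\ref{inductionsection} carries out the induction. Theorems~\ref{torsionthm} and~\ref{mainthm} are proved in Sections~\ref{torsionsection} and~\ref{mainsection}. For the spectral sequences that we use, see \cite[Chapter VII]{Brown}.

\section{Modules over nilpotent groups}\label{algsection}

The aim of this section is Proposition~\ref{criterion}. All nilpotent groups are finitely generated.

\p{Torsion} Let $\cX$ be a subset of a group. An element of a module is \emph{$\cX$-torsion} if it is killed by a product of operators $1-\eta$ with $\eta\in\cX$. A module is $\cX$-torsion if all of its elements are. This property passes to subquotients, extensions and directed unions. A module is \emph{$\cX$-free} if no $\eta\in\cX$ fixes a nonzero element. A module is \emph{built from} a family of modules if it has a finite filtration by subquotients of them. A \emph{character} is a homomorphism $B$ to $(\C,+)$, and $\cX_B$ denotes the set on which it is nonzero.

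\begin{lemma}\label{ore}
Let $\cX$ be a conjugation invariant subset of a nilpotent group $N$. The products of the $1-\eta$, $\eta\in\cX$, form an Ore set in the Noetherian ring $\Z[N]$. Hence the $\cX$-torsion elements of a module form a submodule, and the quotient is $\cX$-free and embeds in the localization.
\end{lemma}

\begin{proof}
A multiplicative set generated by Ore sets is Ore. If $N_1$ is normal in $N_2$, an Ore set of $\Z[N_1]$ that is invariant under $N_2$ is Ore in $\Z[N_2]$. Apply these facts along a subnormal series from $\langle\eta\rangle$ to $N$.
\end{proof}

\p{Types} Let $N$ be nilpotent, with a central subgroup $U\supseteq[N,N]$. Write $\bar\eta$ for the image of $\eta$ in $(N/U)\otimes\Q$. An element of an $N$-module $M$ is \emph{$\eta$-finite} if it is torsion for $\{\eta^ju:j\ge1,\ u\in U\}$. For a subspace $D\subseteq(N/U)\otimes\Q$, let $M(D)$ be the submodule of elements that are $\eta$-finite whenever $\bar\eta\in D$. It contains each element whose stabilizer spans $D$. A \emph{type} of $M\ne0$ is a subspace $D$ of maximal dimension with $M(D)\ne0$. Types serve as an elementary substitute for the Bernstein-type inequalities for quantum tori; compare \cite{BG}.

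\begin{lemma}\label{types}
Let $D$ be a type of $M$.
\begin{enumerate}
\item Some nonzero element of $M(D)$ has a stabilizer spanning $D$.
\item If $\bar\eta\notin D$, then $M(D)$ has no nonzero $\eta$-finite element.
\item The sum of the modules $M(D')$ over all types $D'$ is direct.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\ne0$ be $\eta$-finite and fixed by a subgroup $Z$. We claim that a nonzero element of $\Z[N]y$ is fixed by $Z$ and by some $\eta^ju$ with $j\ge1$. There is a relation $y+\sum_{j=1}^mr_j\eta^jy=0$ with $r_j\in\Z[U]$. For $\zeta\in Z$ and $c=[\zeta,\eta]$, applying $\prod_j(\zeta-c^j)$ gives $\prod_j(1-c^j)y=0$. After replacing $y$ by a nonzero $\Z[U]$-multiple, there is therefore an $e\ge1$ such that every $[\zeta,\eta]^e$ fixes $y$. Then $Z$ fixes $\Z[U,\eta^e]y$. This module is $\eta^e$-finite, which proves the claim.

Iterating the claim and using the maximality of $D$ gives (1) and (2). For (3), take a shortest relation $y_1+y_2+\dots=0$ with $0\ne y_i\in M(D_i)$, and choose $\bar\eta\in D_1\setminus D_2$. A product of operators $1-\eta^ju$ kills $y_1$, but not $y_2$. This gives a shorter relation.
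\end{proof}

\begin{lemma}\label{extension}
Let $N$ be nilpotent of class at most two, let $N_1\supseteq[N,N]$ be a subgroup, and let $B$ be a character of $N_1/[N,N]$. If an $N$-module is $\cX_{B'}$-torsion for every extension $B'$ of $B$ to $N$, then it is $\cX_B$-torsion.
\end{lemma}

\begin{proof}
Otherwise it has a nonzero $\cX_B$-free quotient $M$. Take a type $D$ of $M$ for $U=[N,N]$, spanned by a stabilizer $Z$. Since $B$ vanishes on $Z\cap N_1$, some extension $B'$ vanishes on $Z$. Then $M(D)$ is $\cX_{B'}$-free, a contradiction.
\end{proof}

\p{Symplectic notation} Let $L$ be a lattice with an alternating form and radical $V$, such that $\bL=L/V$ is unimodular of rank $2h$. Embed $L$ as a summand of a unimodular lattice, and let $G_L$ be the group generated by the $t_x$ with $x\in L$. This is the pointwise stabilizer of $L^\perp$, and it does not depend on the embedding. For $\langle x,y\rangle=0$ put
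\[
(x\cdot y)(z)=\langle x,z\rangle y+\langle y,z\rangle x,\qquad e(x,y)=1+x\cdot y=t_{x+y}t_x^{-1}t_y^{-1}.
\]
Let $N(A,A')$ be the group generated by the $t_x$ and $e(x,y)$ with $x\in A$ and $y\in A'$. Fix a summand $L_0\subseteq V$ and set
\[
N=N(V,L),\qquad U=N(V,V),\qquad K=N(L_0,L).
\]
Then $G_L/N=\Sp(\bL)$ and $G_L/K=G_{L/L_0}$. The group $U$ is central, and $N/U=V\otimes\bL$. Types of $G_L$-modules refer to the pair $(N,U)$. We use three kinds of subsets of $G_L$.
\begin{itemize}
\item For primitive $b\in\bL$, let $\Heis(b)=N(\Z b,b^\perp)\subseteq\Sp(\bL)$. Its elements have the form $1+b\cdot u$ with $u\in b^\perp\otimes\Q$. Let $\cX_b$ be the preimage of $\Heis(b)\setminus\{1\}$.
\item A character $\chi$ of $N/KU=(V/L_0)\otimes\bL$ is called \emph{horizontal}. It gives a set $\cX_\chi\subseteq N$. It has \emph{rank one} if it is a nonzero pure tensor $\lambda\otimes\varphi$.
\item Let $V^+=V+\Z\beta$ with $\beta$ primitive in $\bL$, or $V^+=V$ if $h=0$. A \emph{charge} is a character $B$ of $K\,N(V,V^+)$ that vanishes on $K$. We also view it as a pairing $V\times V^+\to\C$, with $B(t_x)=B(x,x)$ and $B(e(x,y))=2B(x,y)$.
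\end{itemize}
For $x,x'\in V$, the commutator of $e(x,y)$ and $e(x',y')$ is $e(x,x')^{\pm\langle y,y'\rangle}$. Lemma~\ref{types}(1) therefore gives:
\begin{equation}\label{isotropic}
\text{the types of a $(\cX_B\cap U)$-free module are isotropic for $B\otimes\langle\cdot,\cdot\rangle$.}
\end{equation}

\begin{lemma}\label{moving}
Let $D$ be a type of a $G_L$-module $M$. If no nontrivial element of $\Heis(b)$ preserves $D$, then no nonzero element of $M(D)$ is $\cX_b$-torsion.
\end{lemma}

\begin{proof}
Each element of $\cX_b$ permutes the summands of $\bigoplus_{\gamma\in\Heis(b)}M(\gamma D)$ with infinite orbits.
\end{proof}

\begin{prop}\label{criterion}
Let $h\ge2$. Suppose that a $G_L$-module is $\cX_b$-torsion for all $b$ and $\cX_\chi$-torsion for all $\chi$ of rank one. Then it is $\cX_B$-torsion for every charge $B\ne0$.
\end{prop}

\begin{proof}
Let $M$ be its quotient by the largest $\cX_B$-torsion $G_L$-submodule, and suppose $M\ne0$. Let $D$ be a type of $M$, and let $A$ be the space of horizontal characters vanishing on $D$.

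Suppose $A=0$, and take $y\ne0$ whose stabilizer spans $D$. This stabilizer meets $\cX_B$. Indeed, if $B$ is nonzero on $V\times V$ we can use a commutator, and otherwise an element of $e(v,\beta)^jKU$ with $B(v,\beta)\neq0$. The same holds for all translates of $y$. So $y$ generates a torsion $G_L$-submodule, a contradiction.

Thus $A\ne0$. By Lemma~\ref{types}(2), $A$ contains no tensor of rank one. By Lemma~\ref{moving}, for each primitive $b$ there is a nonzero $u\perp b$ with $(b\cdot u)A\subseteq A$. This condition on $b$ is Zariski closed, so it holds for all nonzero $b\in\bL_\C$.

Identify $\bL_\C$ with its dual. For $\chi=\sum\lambda_i\otimes x_i\in A$ put $\chi(b)=\sum\langle b,x_i\rangle\lambda_i$. If $\chi(b)\ne0$, then
\[
(b\cdot u)\chi=\chi(b)\otimes u+\chi(u)\otimes b
\]
is a nonzero element of $A$. Hence there are independent $\lambda_1,\lambda_2$ for which the space $A_2$ of elements $\lambda_1\otimes x_1+\lambda_2\otimes x_2$ of $A$ is nonzero. The operators $b\cdot u$ preserve $A_2$. By the displayed formula, a generic $b$ lies in the plane spanned by $x_1,x_2$ for some element of $A_2$. So $\dim A_2\ge2h-1$.

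Every nontrivial linear combination of the maps $x_1,x_2\colon A_2\to\bL_\C$ is injective, since there are no tensors of rank one. This excludes $\dim A_2=2h$, as $x_1^{-1}x_2$ would have an eigenvalue. So $x_1(A_2)$ is a hyperplane $w^\perp$. The nilpotent operators $b\cdot u$ preserve it, and so they kill $w$. But $(b\cdot u)w\ne0$ when $\langle b,w\rangle\ne0$.
\end{proof}

\section{Complexes of curves and arcs}\label{complexsection}

This section proves Proposition~\ref{basepieces} and Lemma~\ref{tethers}. For a complex $\cK$, let $\epsilon(\cK)$ be the largest $e\le\infty$ with $\widetilde H_i(\cK)=0$ for $i\le e-2$. Thus $\epsilon(\emptyset)=0$, and $\epsilon$ is superadditive under joins. We use two known results.
\begin{itemize}
\item (Harer \cite{Harer}) Let $Y$ have nonempty boundary and $\chi(Y)<0$. Its curve complex has $\epsilon\ge-\chi(Y)$ if $Y$ has positive genus, and $\epsilon\ge-\chi(Y)-1$ if $Y$ is planar.
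\item (Kent--Leininger--Schleimer \cite[Theorem 7.2]{KLS}) Let $Y^-$ be obtained from $Y$ by capping a boundary component with a disk. The curves that stay essential and nonperipheral span a complex that maps onto the curve complex of $Y^-$ with trees as fibers. So each subcomplex is homotopy equivalent to its preimage. (If $Y^-$ is a closed torus, the map is an isomorphism.)
\end{itemize}

Let $Y$ be a compact connected surface, and let $\alpha\in H^1(Y;\Z)$ vanish on $\partial Y$. The next lemma is a variant of the contractibility of the complex of cycles \cite{BBM,Hat}.

\begin{lemma}\label{contractible}
Let $\cK$ be a full subcomplex of the curve complex of $Y$ whose vertices satisfy $\alpha(c)=0$. If every closed oriented $1$-manifold dual to $\alpha$ has a component in $\cK$, then $\cK$ is contractible.
\end{lemma}

\begin{proof}
Let $P\subseteq\cK$ be a finite subcomplex, and realize its vertices in minimal position. For a vertex $c$, let $O_c\subseteq P$ be the set where the barycentric coordinate of $c$ exceeds half of the largest one. Thicken $O_c$ along a collar in the cone $CP$. Using a partition of unity, choose a continuous family of smooth maps $f_x\colon Y\to\R/\Z$, $x\in CP$, in the class $\alpha$. We require $f_x$ to be locally constant near $\partial Y$, and near $c$ whenever $x\in\overline O_c$.

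For each $x$, choose a component $c_x\in\cK$ of a regular level set of $f_x$. It persists up to isotopy on a neighborhood $U_x$, which we take to meet only those $\overline O_c$ that contain $x$. If two of the sets $U_x$, $O_c$ meet, then their curves are disjoint. A partition of unity now defines a map $CP\to\cK$ whose restriction to $P$ is homotopic to the inclusion.
\end{proof}

For $\varphi\in H^1(Y;\C)$, let $\cC(Y)$ be the full subcomplex spanned by the curves with $\alpha(c)=0$ and $\varphi(c)\ne0$. Call a boundary component \emph{heavy} if $\varphi$ is nonzero on it, and \emph{light} otherwise. Let $\nu(Y)$ be the largest number of blocks in a partition of the heavy components such that $\varphi$ sums to zero on each block.

\begin{lemma}\label{koszul}
If $\chi(Y)<0$ and $Y$ has a heavy component, then $\epsilon(\cC(Y))\ge-\chi(Y)-\nu(Y)$.
\end{lemma}

\begin{proof}
Let $\cA(Y)$ be spanned by the curves with $\alpha(c)=0$ that do not cut off a planar surface whose other boundary components are all light. This makes sense for any choice of heavy components.

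\p{Step 1: the complex $\cA(Y)$} Suppose that there is a heavy component, and that there are at least two if $Y$ is planar. We claim that $\cA(Y)$ satisfies Harer's bounds. If $\alpha\ne0$, it is contractible by Lemma~\ref{contractible}. Let $\alpha=0$. The claim holds if there are no light components, or if $Y$ is a pair of pants. Otherwise cap a light component $x$ to get $Y^-$. The vertices of $\cA(Y)$ outside the preimage of $\cA(Y^-)$ are the curves enclosing just $x$ and one heavy component. No two of them are adjacent, and the link of each maps isomorphically to $\cA(Y^-)$. So $\cA(Y)$ is homotopy equivalent to the join of $\cA(Y^-)$ with a nonempty set. The claim follows by induction.

\p{Step 2: comparison} We use a bad simplex argument as in \cite{HV}, inducting on the complexity of $Y$. Given a simplex of $\cA(Y)$ not in $\cC(Y)$, cut $Y$ along its curves with $\varphi=0$. Let $Y_i$ be the pieces containing heavy components. Let $\delta\ne\emptyset$ be the set of cutting curves adjacent to them, and let $Y'_j$ be the other pieces of $Y$ cut along $\delta$. Declare the sides of $\delta$ to be the heavy components of $Y_j'$.

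Filter the chains of $(\cA(Y),\cC(Y))$ by the complexity of $\bigsqcup Y_i$. The graded pieces are sums of the complexes spanned by the simplices $\delta\cup\tau$, where $\tau$ is empty or lies in the join of the $\cC(Y_i)$ and the $\cA(Y_j')$. We have $\sum\nu(Y_i)\le\nu(Y)$. Each planar $Y'_j$ is bounded by at least two curves of $\delta$, so there are at most $|\delta|-1$ planar $Y_j'$. The homology of such a complex therefore vanishes below degree
\[
|\delta|-1+\sum\epsilon(\cC(Y_i))+\sum\epsilon(\cA(Y'_j))\ge-\chi(Y)-\nu(Y).
\]
Step 1 and the exact sequence of the pair finish the proof.
\end{proof}

\p{Base pieces} Now let $X$ have genus $h$ and a chosen boundary component $p$. Let $\varphi$ vanish on $\partial X$, and let $\alpha=\langle b,\cdot\rangle$ with $\varphi(b)\ne0$. Then $\cC(X)$ is contractible by Lemma~\ref{contractible}. The \emph{base piece} of a simplex is the complementary piece $X_0$ containing $p$. Filter the chains of $\cC(X)$ by the complexity of $X_0$. The associated graded complex is $\bigoplus C(X_0)$, where $C(X_0)$ is spanned by the simplices with base piece $X_0$.

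Let $X_0$ have genus $h_0$. Call a component of $\partial X_0$ \emph{old} if it lies in $\partial X$, and \emph{new} otherwise. Let $Y_1,\dots,Y_\kappa$ be the components of the complement of $X_0$; some may be annuli. Suppose that $Y_j$ has genus $h_j$ and is bounded by $n_j$ new components and $m_j$ components of $\partial X$. The new components are its heavy ones. Hence $n_j\ge2$ and $\nu(Y_j)\le n_j/2$, and $h-h_0=\sum(h_j+n_j-1)>0$. Put
\[
d_j=2h_j+m_j+2n_j-2-\nu(Y_j),\qquad d=\sum d_j-1,\qquad m=\sum m_j.
\]
Then
\begin{equation}\label{dbound}
d_j\ge\tfrac32(h_j+n_j-1)+m_j-\tfrac12,\qquad d\ge\tfrac32(h-h_0)+m-\tfrac\kappa2-1.
\end{equation}

\begin{prop}\label{basepieces}
The homology of $C(X_0)$ vanishes below degree $d$. It vanishes in all degrees unless for each $j$ there is $\tau_j\in H_1(Y_j)$ with $\varphi(\tau_j)=0$ and $\alpha|_{Y_j}=\langle\tau_j,\cdot\rangle$.
\end{prop}

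\begin{proof}
A simplex with base piece $X_0$ consists of the curves bounding $X_0$ and an arbitrary, possibly empty, simplex of each $\cC(Y_j)$. An annulus contributes one curve and has $d_j=1$. For any other $Y_j$, Lemma~\ref{koszul} gives $n_j+\epsilon(\cC(Y_j))\ge d_j$. If $\tau_j$ does not exist, then $\cC(Y_j)$ is contractible by Lemma~\ref{contractible}.
\end{proof}

\p{Tethers} Consider a surface with marked points, not necessarily connected. Call $\ell$ of the interior marked points \emph{leaves}. Give each leaf a nonempty set of \emph{targets}, which are marked points in its component that are not leaves. A \emph{tether} is an arc from a leaf to one of its targets. A simplex of the \emph{tether complex} is a set of isotopy classes of tethers with distinct leaves and disjoint interiors. The proof of (1) adapts an argument from \cite[Section 3]{BFMWZ}.

\begin{lemma}\label{tethers}
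\begin{enumerate}
\item The tether complex has $\epsilon\ge\ell/2$.
\item If $\ell=2$, the surface is connected of positive genus, and the leaves have one target each, these being distinct interior points, then $\epsilon\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We show by induction that $\widetilde H_i=0$ for $\ell\ge2i+3$. This is clear for $i=-1$. Fix a tether $\gamma$ with leaf $x$. Links of vertices are tether complexes with $\ell-1$ leaves. So any $i$-cycle is homologous to a cycle $z$ with no tether at $x$.

Let $v$ be the arc of $z$ that crosses $\gamma$ nearest to $x$, and push it along $\gamma$ across $x$ to get $v'$. The link of $v$ in $z$ misses the tree formed by $v$ and this segment of $\gamma$. It therefore bounds in the tether complex of the surface cut along this tree, which has $\ell-2$ leaves. The tethers in that complex miss both $v$ and $v'$. So replacing $v$ by $v'$ does not change the class of $z$. Repeating this moves $z$ into the star of $\gamma$.

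(2) Each of the standard Dehn twist generators of the pure mapping class group \cite[Corollary 2.11]{LP} misses one of two disjoint arcs joining consecutive punctures. So this group is generated by the stabilizers of the two ends of an edge. It is transitive on the tethers at each leaf, so the complex is connected.
\end{proof}

\section{Capping boundary components}\label{capsection}

The main result of this section is Proposition~\ref{capping}. We first describe the coefficients that arise in our induction.

\p{Systems} Let $X$ be a compact connected surface with a partition of its boundary components, as in \cite{Put}. Glue a connected surface to each block to get a closed surface, and let $H(X)$ be the image of $H_1(X)$ in its homology. Thus $H(X)$ is $H_1(X)$ modulo the sums of the blocks. The map $\Mod(X)\to G_{H(X)}$ is onto. Indeed, it is onto modulo $N$, and disk pushing a component $v$ realizes $t_v$ and all $e(v,y)$.

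Let $L_0\subseteq V\subseteq L$ be as in Section~\ref{algsection}, with an identification $L/L_0=H(X)$. Put
\[
\Gamma=G_L\times_{G_{H(X)}}\Mod(X),\qquad\cI(X)=\ker(\Gamma\to G_L).
\]
A \emph{system} consists of these data and a $\Gamma$-module $F$ with the following property.
\begin{itemize}
\item[(E)] For each curve $c\subseteq X$, possibly peripheral, $F$ is torsion for the set of elements $(t_{\tilde c},T_c)$, where $\tilde c\in L$ lifts $[c]$.
\end{itemize}
The groups $H_k(\cI(X);F)$ are then $G_L$-modules. The basic example is $X=S_g^1$, $L=H$ and $F=\Z$. We use the same letter for a boundary component and its class. A component $v$ is \emph{charged} by $B$ if $B(v,V^+)\ne0$. The components sum to zero, so a nonzero charge charges at least two of them.

\p{Restriction} A base piece $X_0$ inherits a partition from the closed surface. It carries a system with the same $L_0$ and $F$, whose lattice $L'\subseteq L$ is the preimage of $H(X_0)$. The kernel of $\cI(X_0)\to\cI(X)$ is central and free abelian, and it acts trivially on $F$. A system on a closed surface also pulls back to the surface obtained by removing a disk.

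\begin{lemma}\label{descent}
Let $\widetilde\cI\to\cI$ be the map from $\cI(X_0)$ onto its image, or the map obtained by filling the disk just mentioned. Let $\cX$ generate a unipotent group. If $H_q(\widetilde\cI;F)$ is $\cX$-torsion for $q\le k$, then so is $H_q(\cI;F)$.
\end{lemma}

\begin{proof}
The map is a composite of maps whose kernel $A$ is central and free abelian, or is the fundamental group of the closed surface. For these, $E^2_{q,j}=H_q(\cI;F)\otimes H_j(A)$, and $\cX$ acts unipotently on $H_j(A)$. Now induct on $q$.
\end{proof}

\p{Capping} Let $h\ge1$ and let $S$ be a set of boundary components. Cap them with disks to get $X_S$. Keep $L$, and replace $L_0$ by the preimage $L_S$ of the span of $S$. Disk pushing shows that $\Gamma$ surjects onto the group $\Gamma_S$ of $X_S$, and that there is an exact sequence
\[
1\to J_S\to\cI(X)\to\cI(X_S)\to1.
\]
For an essential nonperipheral curve $c\subseteq X_S$, the curves of $X$ that become isotopic to $c$ span a complex $\cK(c)$. It is contractible by \cite{KLS}.

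The $\Gamma_S$-modules $H_q(J_S;F)$ again satisfy (E). To see this, use the action on $\cK(c)$. The abelian group generated by the $(t_{\tilde c},T_c)\in\Gamma_S$ acts on the resulting spectral sequence. The stabilizer in $J_S$ of a simplex centralizes the twist about any of its vertices. Its homology is therefore torsion by (E) for $F$. If $c$ is peripheral, the corresponding boundary twist of $X$ centralizes all of $J_S$.

Let $M=H_k(\cI(X);F)$. The Hochschild--Serre spectral sequence gives $G_L$-submodules $M^{S,q}$ with these properties:
\begin{itemize}
\item $M^{S,q}$ is built from the $H_{k-j}(\cI(X_S);H_j(J_S;F))$ with $j\ge q$;
\item $M/M^{S,q}$ is built from those with $j<q$;
\item $M^{S,q}\subseteq M^{S',q}$ when $S\subseteq S'$.
\end{itemize}
The subgroup $N(L_S,L)$ of $\Gamma_S$ centralizes $\cI(X_S)$. So if a coefficient module is torsion for a subset of $N(L_S,L)$, then so is its homology over any subgroup of $\cI(X_S)$.

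Put $\rho(n)=\lceil n/2\rceil$, except that $\rho(2)=2$ when $h\ge2$. This function is subadditive. Moreover,
\begin{equation}\label{rhobound}
\rho(n)\ge1+n/4\quad\text{if $n\ge3$, or if $n=2$ and $h\ge2$.}
\end{equation}
When we speak of the sign of a value of a charge $B$, we mean the sign of its real part. We first rescale $B$ so that all nonzero values have nonzero real part.

\begin{lemma}\label{unlinked}
Let $B$ be a charge with $B(v,v')=0$ and $B(v,\beta)\ne0$ for all $v,v'\in S$. Then $H_q(J_S;F)$ is torsion for $\cX_B\cap N(L_S,V^+)$ when $q<\rho(|S|)$.
\end{lemma}

\begin{proof}
Choose a nonseparating curve $c\subseteq X_S$ of class $\beta$. Let $\Lambda$ be the preimage in $\Gamma$ of the abelian subgroup $N(L_S,V^+)$ of $\Gamma_S$. It acts on $\cK(c)$. Let $\sigma$ be a simplex. Each piece of $X$ cut along $\sigma$ is bounded by two sides of curves of $\sigma$, with classes $\beta$ and $-\beta$ modulo $L_S$. Collapse all boundary components of the pieces to marked points. Let the elements of $S$ be leaves. The target of $v$ is the side $w$ of its piece with $B(v,w)$ positive.

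Consider a simplex of the tether complex. It joins some target $w$ to a nonempty set of leaves, with sum $x$. Let $w'$ be the curve surrounding $w$ and these tethers. The twists $T_w$ and $T_{w'}$ centralize the stabilizer of the simplex in $(J_S)_\sigma$. By (E), $F$ is torsion for the elements $(t_{\tilde w'}t_{\tilde w}^{-1},T_{w'}T_w^{-1})$. These lie in $\Lambda$, and $B$ takes the value $2B(x,w)\ne0$ on them. So the homology of the stabilizer is torsion in all degrees. By Lemma~\ref{tethers}(1), $H_q((J_S)_\sigma;F)$ is torsion for $q<|S|/2$. The same follows for $J_S$.

Finally, let $|S|=2$ and $h\ge2$. If $\sigma$ is a vertex, we may give the two leaves different targets, whatever the signs. Lemma~\ref{tethers}(2) then shows that $H_1((J_S)_\sigma;F)$ is torsion. Hence so is $H_1(J_S;F)$.
\end{proof}

\begin{lemma}\label{twostage}
Let $S=S_1\sqcup S_2$ and $q=\rho(|S_1|)+\rho(|S_2|)$. Then $M/M^{S,q}$ is built from $G_L$-modules of two kinds.
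\begin{enumerate}
\item Those of the first kind are $\cX_B$-torsion for each $B$ that charges all of $S_1$ and vanishes on $S_1\times S_1$.
\item Those of the second kind are $\cX_\chi$-torsion for each horizontal $\chi$ such that, for some primitive $\beta$, the function $\chi(\,\cdot\otimes\beta)$ is zero on $S_1$ and nowhere zero on $S_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j<q$, the module $H_j(J_S;F)$ is built from the $H_{j_2}(J_S/J_{S_1};H_{j_1}(J_{S_1};F))$ with $j_1<\rho(|S_1|)$ or $j_2<\rho(|S_2|)$. In the first case apply Lemma~\ref{unlinked} to $S_1$, after adding a generic element of $V$ to the vector $\beta$ of the charge. In the second case apply it to $S_2$ on $X_{S_1}$, with the charge that agrees with $\chi$ on $N(V,V+\Z\beta)$.
\end{proof}

\begin{prop}\label{capping}
If $S$ contains $s$ components charged by $B$, then $M/M^{S,\rho(s)}$ is $\cX_B$-torsion.
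\end{prop}

\begin{proof}
We may assume that all of $S$ is charged. Apply Lemma~\ref{twostage} to every $S_1\subseteq S$ with $B(S_1,S_1)=0$, and take a common refinement of the filtrations. Suppose that a factor is not $\cX_B$-torsion. It is then of the second kind for every such $S_1$. Let $D$ be a type of its quotient by the $(\cX_B\cap U)$-torsion. Let $\chi$ be a generic horizontal character vanishing on $D$, and put
\[
S_1=\{v\in S:\chi(v\otimes\bL)=0\}=\{v\in S:v\otimes\bL\subseteq D+L_0\otimes\bL_\Q\}.
\]
By \eqref{isotropic} we have $B(S_1,S_1)=0$. So the factor is $\cX_\chi$-torsion, contrary to Lemma~\ref{types}(2).
\end{proof}

For planar surfaces we use the following instead.

\begin{lemma}\label{planar}
Let $X$ be planar and let $B$ be a charge. Choose $\ell$ boundary components as leaves, and give each of them one of the other components as its target. Suppose that for each target $w$, the leaves $v$ assigned to it are pairwise $B$-orthogonal and the values $B(v,w)$ are nonzero of the same sign. Then $H_q(\cI(X);F)$ is $\cX_B$-torsion for $q<\ell/2$.
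\end{lemma}

\begin{proof}
If a boundary component has $B(v,v)\ne0$, then (E) and the centrality of $T_v$ give torsion in all degrees. Otherwise the curve $c$ surrounding a target and a nonempty set of its tethers has $B(c,c)\ne0$. By (E), all stabilizers in the tether complex have torsion homology. Apply Lemma~\ref{tethers}(1).
\end{proof}

\section{The induction on the genus}\label{inductionsection}

Put $f(h)=(3h-5)/2$. This section proves the following result.

\begin{prop}\label{induction}
Consider a system on a surface $X$ of genus $h\ge1$, and let $M=H_k(\cI(X);F)$.
\begin{enumerate}
\item If $X$ has at most one boundary component and $k<f(h)$, then $M$ is $\cX_b$-torsion for all $b$.
\item Suppose that $X$ has $n\ge2$ boundary components, and that $\chi=\lambda\otimes\varphi$ has rank one, with $\lambda$ nonzero on each of them. If $k<f(h)+1+n/4$, then $M$ is $\cX_\chi$-torsion.
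\item Suppose that $B$ charges $n\ge2$ boundary components. If $k<f(h)+1+n/4$, then $M$ is $\cX_B$-torsion.
\end{enumerate}
\end{prop}

For $h=1$, part (1) is empty, (3) follows from Proposition~\ref{capping}, and (2) follows from (3). So let $h\ge2$ and assume the proposition in lower genus.

\p{Reduction to base pieces} Let $\cX$ be a conjugation invariant subset of a unipotent subgroup of $G_L$ whose preimage in $\Gamma$ preserves $\cC(X)$. To prove that $M$ is $\cX$-torsion, it suffices to check the following whenever $C(X_0)$ is not acyclic:
\begin{equation}\label{reduction}
H_q(\cI(X_0);F)\text{ is $(\cX\cap G_{L'})$-torsion for }q+d\le k.
\end{equation}
Indeed, since $\cC(X)$ is contractible, $M$ is built from direct sums of the hyperhomology groups $H_k(\cI(X)_{X_0};F\otimes C(X_0))$. By Lemma~\ref{ore}, we may treat one summand at a time. The group $\Mod(X_0)$ acts trivially on $C(X_0)$. The image of $\cI(X_0)$ is normal in $\cI(X)_{X_0}$, and the quotient commutes with $G_{L'}$. So each summand is torsion by Proposition~\ref{basepieces}, Lemma~\ref{descent} and the Hochschild--Serre spectral sequence.

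We write $V'$, $U'$ and $K'$ for the objects attached to $L'$.

\begin{lemma}\label{estimate}
Let $X$ have one boundary component, and let $B$ be a charge for a base piece $X_0$. Suppose that $B$ charges at least one of the new components, and all but at most $s$ of them. Suppose that $B(v+v',V')=0$ whenever two components $v,v'$ of the same $\partial Y_j$ have $\varphi(v+v')=0$. Then $H_q(\cI(X_0);F)$ is $\cX_B$-torsion for $q+d<f(h)-s/4$.
\end{lemma}

\begin{proof}
If $h_0\ge1$, then \eqref{dbound} gives $q<f(h_0)+1+(2\kappa-s)/4$, and part (3) in genus $h_0$ applies.

Let $h_0=0$. As in Lemma~\ref{planar}, we may assume that $B(v,v)=0$ for all boundary components. Choose one pair $\{v,v'\}$ as in the statement from each $\partial Y_j$ that has one. Say that there are $\pi$ such pairs. For the other $j$ we have $\nu(Y_j)\le n_j/3$, so $d_j\ge\frac32(h_j+n_j-1)$. Hence $d\ge\frac32h-\frac\pi2-1$ and $q<\frac12(\pi-\frac s2)$. Discard the uncharged pairs, of which there are at most $s/2$. By Lemma~\ref{planar}, it suffices to find as many leaves as there are pairs left.

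Join two pairs by an edge if they are not $B$-orthogonal. An isolated pair has a member $v$ with $B(v,w)$ positive for some component $w$ outside the remaining pairs. Make $v$ a leaf with target $w$. Cover the other vertices by as many disjoint stars as possible, each with at least one edge. By maximality, each of them induces a star or a triangle. Take an induced star with center $\{w,w'\}$ and $j$ further pairs. Give each member of these pairs the target $w$ or $w'$ with which it pairs positively. This yields $2j\ge j+1$ leaves. The six components in a triangle split into three couples that are not $B$-orthogonal, which yields three leaves.
\end{proof}

\subsection{The proof of part (1)}
By Lemma~\ref{descent}, we may assume that $X$ has one boundary component. Take $\alpha=\langle b,\cdot\rangle$, and take $\varphi$ injective on $H_1(X)$. If $C(X_0)$ is not acyclic, then $\alpha$ vanishes on every $Y_j$, so $b$ lifts to $L'$. The elements $e(x,b)$ with $x\in V'\setminus L_0$ lie in $\cX_b$. Choose a character of $K'\,e(V',b)$ with kernel $K'$. Every charge extending it charges all new components, and the last hypothesis of Lemma~\ref{estimate} holds because $\varphi$ is injective. Lemmas~\ref{estimate} and~\ref{extension} give \eqref{reduction}.

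\subsection{The proof of part (2)}
Use the given $\varphi$, any $b$ with $\varphi(b)\ne0$, and any boundary component $p$. Let $S_0$ and $S_1$ be the sets of old and new components of a base piece $X_0$. Put $s_i=|S_i|$ and $s=s_0+s_1$. Then $s_1\ge2\kappa$ and $n=s_0+m$. By \eqref{dbound}, we must treat $M_0=H_q(\cI(X_0);F)$ for
\begin{equation}\label{qbound}
q<f(h_0)+2+\tfrac s4-\tfrac{3m}4.
\end{equation}
Restrict $\chi$ to $K'N(V\cap V',V')$, and let $B$ be any extension of it to $K'U'$. By Lemma~\ref{extension}, it suffices to show that $M_0$ is $\cX_B$-torsion. For old $v$ we have $2B(v,\cdot)=\lambda(v)\varphi$. So old components are orthogonal to each other and to no new component. By (E), we may assume that $B(v,v)=0$ for all components.

\p{Case 1: $h_0=0$} Fix a new component $w$. At least half of the old components other than $p$ pair with $w$ with the same sign. Make them leaves with target $w$. Among the other new components, choose a maximal family of disjoint couples that are not orthogonal. Each couple gives one leaf. The components left over are pairwise orthogonal, and at least half of them can be given the target $p$. We obtain at least $(s-2)/2$ leaves. Since $q<(s-2)/4$, Lemma~\ref{planar} applies.

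\p{Case 2: $h_0=1$} Here $q<1+s/4\le\rho(s)$. Apply Proposition~\ref{capping} to every charge extending $B$, and then Lemma~\ref{extension}.

\p{Case 3: $h_0\ge2$} The set $\cX_B\subseteq K'U'$ is invariant under $G_{L'}$. Suppose that the quotient $\overline M$ of $M_0$ by its $\cX_B$-torsion is nonzero, and let $D$ be a type of it. As in Case 2, $M_0^{S,\rho(|S|)}$ surjects onto $\overline M$ for each $S$. If $S$ contains $S_0$ or $S_1$, then
\begin{equation}\label{gain}
\rho(|S|)\ge1+\tfrac{|S|}4-\tfrac{3m}4.
\end{equation}
This follows from \eqref{rhobound} unless $|S|=1$, in which case $m\ge1$.

Let $E$ be the quotient of $V'_\C$ by the radical of $B$. Let $A$ be the space of linear functions on $E\otimes\overline{L'}$ that vanish on the image of $D$. By \eqref{isotropic}, $\dim A\ge h_0\dim E$.

We claim that no nonzero $\chi'\in A$ vanishes on $S_0\otimes\overline{L'}$ or on $S_1\otimes\overline{L'}$. Otherwise, let $S$ be the set of all components $v$ with $\chi'(v\otimes\overline{L'})=0$. By \eqref{qbound} and \eqref{gain}, $\overline M$ is built from homology groups of systems on $(X_0)_S$ in degrees below $f(h_0)+1+(s-|S|)/4$. For generic $\beta$, the character $\chi'$ restricts to a charge of these systems that charges all $s-|S|$ boundary components. By part (3) in genus $h_0$, the module $\overline M$ is $\cX_{\chi'}$-torsion. This contradicts Lemma~\ref{types}(2) and proves the claim.

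The old components span the isotropic line through $p$ in $E$. So the claim gives $\dim A\le2h_0$, and $E$ is a hyperbolic plane. The new components lie on its other isotropic line, spanned by a vector $w$. By the claim again, the image of $D$ spans the graph
\[
\{p\otimes x+w\otimes\theta x\}
\]
of an automorphism $\theta$ of $\overline{L'}\otimes\C$. Isotropy says that $\langle x,\theta y\rangle$ is symmetric. Choose a primitive $b'$ with $\langle b',\theta b'\rangle\ne0$. An element $1+b'\cdot u\neq1$ preserving $D$ would commute with $\theta$. Then $\theta$ would preserve the image of $b'\cdot u$, which is isotropic and contains $b'$. This is impossible, so Lemma~\ref{moving} applies to $b'$.

The vectors $b'$ and $\theta b'$ are independent, so some $\chi'\in A$ has $\chi'(w\otimes b')=0\ne\chi'(p\otimes b')$. Put $S=S_0\cup S_1$ and $M_1=M_0^{S,\rho(s_0)+\rho(s_1)}$. By Lemmas~\ref{twostage} and~\ref{extension}, $M_0/M_1$ is $(\cX_B\cup\cX_{\chi'})$-torsion. Since $\overline M(D)$ is free for this set, the image of $M_1$ meets it nontrivially. By \eqref{qbound} and \eqref{gain}, $M_1$ is built from homology groups of systems on a closed surface in degrees below $f(h_0)$. It is therefore $\cX_{b'}$-torsion, by part (1) in genus $h_0$. This contradicts Lemma~\ref{moving}.

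\subsection{The proof of part (3)}
For a set $S$ of boundary components, let $n(S)$ be the number of charged ones. Put $M^*=\bigcap_SM^{S,\rho(n(S))}$. By Proposition~\ref{capping}, $M/M^*$ is $\cX_B$-torsion. Taking $S$ to be the whole boundary, \eqref{rhobound} and part (1) show that $M^*$ is $\cX_b$-torsion for all $b$.

Given $\chi=\lambda\otimes\varphi$ of rank one, take $S$ to be the set of components killed by $\lambda$. The surface $X_S$ has $n'\ge n-n(S)$ boundary components, and $k-\rho(n(S))<f(h)+1+n'/4$. So $M^*$ is $\cX_\chi$-torsion by part (2). By Proposition~\ref{criterion}, $M^*$ is $\cX_B$-torsion. This completes the proof of Proposition~\ref{induction}.\qed

\section{The proof of Theorem~\ref{torsionthm}}\label{torsionsection}

By Lemma~\ref{descent}, it suffices to treat $X=S_g^1$. Call a module \emph{$t_a$-torsion} or \emph{$t_a$-free} if it is torsion or free for $\{t_a^j:j\ge1\}$. Suppose that the theorem fails. Let $k<f(g)-\frac32$ be the least degree in which $M=H_k(\cI_g^1;\Z)$ is not $t_a$-torsion.

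We use types for the pair $(\Heis(a),\langle t_a\rangle)$. The types of a $t_a$-free module are isotropic, so they have the form $(V/\Z a)\otimes\Q$ for isotropic summands $V\subseteq H$ containing $a$. We write $V/a$ for this space. Put
\[
\cX_V=\{t_a^j:j\ne0\}\cup\{\eta\in\Heis(a):\bar\eta\notin V/a\}.
\]
Let $r$ be the least dimension of a type of a nonzero $t_a$-free $\Heis(a)$-subquotient of $M$. It is the same for all primitive vectors $a$. For some $V$ of rank $r+1$, the module $M$ is not $\cX_V$-torsion.

For a base piece $X_0$, let $V_0$ be the span of its boundary classes, and let $H(Y)\subseteq H$ be the span of the $H_1(Y_j)$. Then $H(X_0)=H(Y)^\perp$ and $H(X_0)\cap H(Y)=V_0$.

\subsection{The case $r\le1$}
Take $\alpha=\langle a,\cdot\rangle$ and $\varphi$ injective. We reach a contradiction by checking \eqref{reduction} for $\cX_V$. By Proposition~\ref{basepieces}, we may assume $a\in H(X_0)$. Any $s$ new components span a lattice of rank at least $s/2$, so at most four of them lie in $V$.

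If $V_0\not\subseteq V$, take a character of $e(V_0,a)$ with kernel $e(V_0\cap V,a)$. If $a\in V_0\subseteq V$, take a nonzero character of $\langle t_a\rangle$. In both cases Lemma~\ref{estimate} with $s=4$ applies to every extension, and Lemma~\ref{extension} gives \eqref{reduction}.

In the remaining case $V_0=\Z c\subseteq V$ and $a\notin V_0$. Then $\kappa=1$, $d=2h_1$ and $h_0=g-1-h_1\ge1$. So we must treat $M_0=H_q(\cI(X_0);\Z)$ for $q<f(h_0)$. Let $b$ be a primitive vector of $\overline{L'}$ proportional to $a$. Capping the whole boundary and using Proposition~\ref{induction}(1), we see that $M_0$ is $\cX_b$-torsion. The element $t_c$ acts trivially. By Proposition~\ref{induction}(3), every element of $M_0$ is $e(c,w)$-finite for all $w\in L'$.

By Lemma~\ref{types}, every nonzero subquotient of $M_0$ thus has a nonzero vector fixed by a finite index subgroup of $N(\Z c,L')$. So it suffices to treat a $G_{L'}$-subquotient on which a finite index subgroup $N_0$ of $N(\Z c,L')$, normal in $G_{L'}$, acts trivially. The group $N_0(\Heis(a)\cap G_{L'})$ has finite index in the preimage of $\Heis(b)$, and $V\otimes\Q$ is spanned by $a$ and $c$. Hence for some $e\ge1$, the set $\cY=\{\gamma^e:\gamma\in\cX_b\}$ lies in $N_0\cX_V$. The quotient of our module by its $\cY$-torsion is $\cX_b$-free by Lemma~\ref{ore}, so it is zero. The module is therefore $(\cX_V\cap G_{L'})$-torsion, as required.

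\subsection{The structure of $M$ when $r\ge2$}
Let $P\subseteq\Sp(2g,\Z)$ be the stabilizer of $a$. For $V$ of rank $r+1$, let $M_V$ be the quotient of $M$ by its $\cX_V$-torsion.

An element $z\in M$ has nonzero image in only finitely many $M_V$. Indeed, the Noetherian module $\Z[\Heis(a)]z$ has a finite filtration in which each factor $Q$ is $t_a$-torsion or satisfies $Q=Q(D)$ with $\dim D\ge r$. Such a factor is $\cX_V$-torsion unless $D=V/a$.

Let $T\subseteq V$ be a summand of rank $r$ with $a\notin T$. Put $N_V=N(V,V^\perp)$ and
\[
\cY_T=\{\eta\in N_V:\bar\eta\notin T\otimes(V^\perp/V)_\Q\}\cup\{t_v^j:v\in V\setminus T,\ j\ne0\}.
\]
Let $W_T$ be the localization of $M_V$ at $\cY_T$, given by Lemma~\ref{ore}.

\begin{lemma}\label{radical}
Some $W_T$ is nonzero.
\end{lemma}

\begin{proof}
Repeatedly divide $M$ by its $t_a$-torsion and by the submodules $M(D)$ with $\dim D>r$, continuing transfinitely. By the definition of $r$, we end with a nonzero $t_a$-free $P$-module $M'$ whose types have dimension $r$. Let $V/a$ be one of them and put $Q=M'(V/a)$. Then $Q$ is $\cX_V$-free and embeds in $M_V$.

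Let $D_0$ be a type of $Q$ for the pair $(N(V,V),1)$. Let $B$ be a character of $N(V,V)$ whose kernel spans $D_0$. Then $B(a,a)\ne0$. Since $Q$ is $e(a,x)$-finite for all $x\in V$, the summand $T=\{x\in V:B(a,x)=0\}$ has rank $r$. Let $D$ be a type of $Q(D_0)$ for $(N_V,N(V,V))$, and put $Q_1=Q(D_0)(D)$. We will show that $Q_1$ is $\cY_T$-free.

Let $T'\subseteq T$ be a summand of rank $r-1$, and let $V'$ be the saturation of $T'+\Z a$. The group $N_{V'}$ fixes $V'$ pointwise, preserves $V$, and acts trivially on $V^\perp/V$. Let $R$ be the sum of the $N_{V'}$-translates of $Q_1$. By Lemma~\ref{types}(3), it is the direct sum of the distinct translates. Let $D'$ be a type of $R$ for $(N_{V'},N(V',V'))$. By \eqref{isotropic}, it is isotropic for $B|_{V'}\otimes\langle\cdot,\cdot\rangle$. It contains $a\otimes v$ for $v\in V\setminus V'$. For a primitive $b\in V'^\perp$ with $\langle b,v\rangle\ne0$, put
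\[
V_b=\{x\in V':x\otimes b\in D'\}.
\]
Isotropy gives $V_b\subseteq T'$.

\p{Claim: $V_b=T'$} An element $1+b\cdot u$ of $\Heis(b)$ preserves $V$ if and only if $u\in V'_\Q$. To see this, apply $b\cdot u$ to $v$ and pair the result with $v$. Consider the conjugation invariant subset
\[
\cX=\{t_b^j:j\ne0\}\cup\{1+b\cdot u:u\perp a,\ u\notin(V_b+\Z b)_\Q\}
\]
of $\Heis(b)$. It lies in $P$. The translates of $R(D')$ under $\Heis(b)\cap P$ form a direct sum indexed by the translates of $V$. This sum is $\cX$-free, since an element of $\cX$ preserving $V$ has $u\in V'_\Q\setminus(V_b)_\Q$ and so fixes nothing in $R(D')$. Hence $M$ has a nonzero $\cX$-free quotient as a $\Heis(b)$-module. A type of this quotient has dimension at least $r$, and its intersection with $a^\perp$ lies in the span of $V_b$. So $r\le\rk V_b+1$, which proves the claim.

\medskip
The vectors $b$ span $V'^\perp$ rationally, so $D'\supseteq T'\otimes(V'^\perp/V')$. Hence $B(T',T')=0$. Moreover, some translate of $Q_1$ has a nonzero element that is $e(x,w)$-finite for all $x\in T'$ and $w\in V^\perp$. So $D\supseteq T'\otimes(V^\perp/V)$. Since $r\ge2$ and $T'$ was arbitrary, we conclude that $B(T,T)=0$ and $D\supseteq T\otimes(V^\perp/V)$.

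It follows that $B(v,v)\ne0$ for $v\in V\setminus T$, and that $D_0$ and $t_a$ span $N(V,V)\otimes\Q$. If $D$ contained some $a\otimes w\ne0$, then some $e(a,w)^jt_a^i$ with $j\ge1$ would therefore fix a nonzero element of $Q_1$. This is impossible because $Q$ is $\cX_V$-free. So $D=T\otimes(V^\perp/V)_\Q$, and $Q_1$ is $\cY_T$-free.
\end{proof}

\subsection{The case $r\ge2$}
Each $T$ as above determines $V=V(T)$. Let $\widehat W=\prod_TW_T$, and let $W\subseteq\widehat W$ consist of the elements supported over finitely many $V$. We have constructed a nonzero $P$-map $M\to W$.

Let $\Pi$ be the preimage of $P$ in $\Mod(S_g^1)$. The central elements $1-t_a^j$ act invertibly on $W$ and $\widehat W$, and $H_q(\cI_g^1;\Z)$ is $t_a$-torsion for $q<k$. So $\Ext_P^*(H_q(\cI_g^1;\Z),W)=0$ for $q<k$, and $H^k(\Pi;W)=\Hom_P(M,W)$. The same holds for $\widehat W$. Hence
\begin{equation}\label{nonzero}
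H^k(\Pi;W)\to H^k(\Pi;\widehat W)\quad\text{is nonzero.}
\end{equation}
We will factor this map through a group that vanishes.

\p{A cochain complex} Take $\alpha=\langle a,\cdot\rangle$. Let $\cC$ be the complex $\cC(X)$ for an injective $\varphi$. Let $\cC_T\subseteq\cC$ be the one for a $\varphi$ with kernel $T$. Each $\cC_T$ is contractible. A \emph{cone} for a base piece $X_0$ is a set
\[
\Big\{\prod_{c\in\mu}t_c^{n_c}V_1:n_c\ge0\Big\},
\]
where $V_1$ is one of the summands $V$ and $\mu\in\cC$ has base piece $X_0$. A cone for a larger base piece is contained in a cone for $X_0$.

Let $C^\bullet\subseteq\prod_TC^\bullet(\cC_T;W_T)$ consist of the cochains $\xi$ with the following property. For each simplex $\sigma$, the set of $V(T)$ with $\xi(\sigma,T)\ne0$ lies in finitely many cones for the base piece of $\sigma$. This is a $\Pi$-invariant subcomplex. It receives $W$ as constant cocycles, and the full product is a resolution of $\widehat W$. So the map \eqref{nonzero} factors through the hypercohomology $H^k(\Pi;C^\bullet)$. We show that this group is zero.

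Filter $C^\bullet$ by base pieces. Let $\Pi_0\subseteq\Pi$ be the subgroup preserving a base piece $X_0$ and each of its boundary components. Split the part of the graded complex belonging to $X_0$ into finitely many $\Pi_0$-invariant summands, according to the following data about $T$ and $V=V(T)$:
\begin{itemize}
\item which new components lie in $V$, and which lie in $V^\perp$;
\item which sums of distinct new components lie in $T$ (this determines $d$);
\item whether $a\in H(X_0)_\Q+(T\cap H(Y))_\Q$.
\end{itemize}
By Shapiro's lemma, it suffices to show that $H^i(\Pi_0;C_0^\bullet)=0$ for $i<f(g)$ and each summand $C_0^\bullet$.

\p{Case 1: a new component $v$ lies in $V$ or outside $V^\perp$} The twist $T_v$ is central in $\Pi_0$, so it suffices to show that $1-t_v$ is invertible on $C_0^\bullet$. If $v\in V$, this holds because $v\notin T$, so that $t_v\in\cY_T$.

Let $v\notin V^\perp$. We claim that $t_v^{-n}V$ lies in a given cone for only finitely many $n\ge0$. Otherwise, Dickson's lemma gives two comparable tuples of exponents. Then some $\gamma=\prod_{c\in\mu}t_c^{m_c}$ with all $m_c\ge0$ and $m_v>0$ preserves $V$. For $x\in V$ we get
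\[
0=\langle\gamma x,x\rangle=\sum m_c\langle c,x\rangle^2.
\]
So $v\in V^\perp$, a contradiction. By the claim, $\sum_{n\ge0}t_v^n$ is well defined on $C_0^\bullet$. It preserves the support condition and is inverse to $1-t_v$.

\p{Case 2: all new components lie in $V^\perp\setminus V$} We first show that $C_0^\bullet$ is exact below degree $d$, and exact everywhere if $a\notin H(X_0)_\Q+(T\cap H(Y))_\Q$. Let $\Omega$ be the set of summands $T\subseteq a^\perp$ of any rank that omit $a$ and contain exactly the prescribed sums of new components. In the second situation, impose its defining condition as well. Then $\Omega$ is closed in $\{0,1\}^H$, and hence compact.

For each $T\in\Omega$, Proposition~\ref{basepieces} says that the chain complex $C(X_0)$ of $\cC_T$ is exact in the stated range. A given finite chain lies in $\cC_T$ for an open and closed set of $T$. By induction on dimension, we can therefore choose chain contractions $\psi_T$ in this range such that $\psi_T(\sigma)$ takes finitely many values for each $\sigma$. The dual operator preserves the support condition. This proves exactness.

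We may thus assume that each $T$ in our summand has a nonzero $a_T\in H(X_0)$ proportional to $a-\tau$, for some $\tau\in(T\cap H(Y))_\Q$. Then $a_T\in V\setminus T$. The saturation $V_1$ of $V_0+\Z a_T$ does not depend on $T$. The abelian group $Z=N(V_0,V_1)$ is normalized by $\Pi_0$. It fixes $a$ and each of these $T$.

Choose an injective character of $(V/T)\otimes(V^\perp/V)$, and pull it back to $Z\cap N_V$. It is nonzero on $e(v,a_T)$ for each new $v$, and it vanishes on $N(T\cap V_0,V_0)$. So every charge extending it satisfies Lemma~\ref{estimate} with $s=0$. Let $\cI_0$ be the image of $\cI(X_0)$ in $\cI_g^1$. By Lemmas~\ref{extension} and~\ref{descent}, $H_q(\cI_0;\Z)$ is $(Z\cap\cY_T)$-torsion for $q+d<f(g)$.

Thus $\Ext_Z^*(Q,W_T)=0$ for each cyclic subquotient $Q$ of this module. The functors $\Ext_Z^i(Q,-)$ commute with products and directed unions, and each term of $C_0^\bullet$ is a product of directed unions of products of the $W_T$. Filtering $H_q(\cI_0;\Z)$ by cyclic modules, we find that the hyperext groups
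\[
\Ext_Z^i(H_q(\cI_0;\Z),C_0^\bullet)
\]
vanish for all $i$ if $q+d<f(g)$. By exactness, they also vanish for all $q$ if $i<d$. Let $\Lambda$ be the normal subgroup of $\Pi_0$ of mapping classes that are supported on $X_0$ and map into $Z$. It is an extension of $Z$ by $\cI_0$, so $H^i(\Lambda;C_0^\bullet)=0$ for $i<f(g)$. The same then holds for $\Pi_0$.

\medskip
This contradicts \eqref{nonzero} and completes the proof of Theorem~\ref{torsionthm}.\qed

\section{The proof of Theorem~\ref{mainthm}}\label{mainsection}

Put $G=\Sp(2g,\Z)$. We need Tavgen's theorem \cite{Tav} in the form given in \cite{Gai2}: for $g\ge2$ there are $x_1,\dots,x_m\in H$ with $G=\langle t_{x_1}\rangle\cdots\langle t_{x_m}\rangle$.

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $\cI$ be $\cI_g$ or $\cI_g^1$, and induct on $k$. The mapping class group and $G$ are of type $FP_\infty$ \cite{Harer,BS}. So $H_*(\cI;\Z)$ is the homology of a complex of finitely generated free $\Z[G]$-modules. Its homology groups below degree $k$ are finitely generated abelian groups, and hence of type $FP_\infty$ over $\Z[G]$. Going up one degree at a time, the modules of cycles in degrees at most $k$ are of type $FP_\infty$. Thus $H_k(\cI;\Z)$ is generated over $\Z[G]$ by a finitely generated subgroup $A$.

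By Theorem~\ref{torsionthm}, the translates of a finitely generated subgroup under any $\langle t_x\rangle$ span a finitely generated subgroup. Applying this $m$ times shows that
\[
H_k(\cI;\Z)=\Z[\langle t_{x_1}\rangle]\cdots\Z[\langle t_{x_m}\rangle]A
\]
is finitely generated.
\end{proof}

\end{document}
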